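\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\title{On the Kähler classes of toric threefolds\\ that contain extremal metrics}
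\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the set of Kähler classes containing an extremal metric need not be semialgebraic. On a smooth projective toric threefold, we construct a semialgebraic family of classes $\alpha(s,t)$ which contain a metric of constant scalar curvature exactly when $t>\log s$. The walls of K-stability can therefore be transcendental. The proof relaxes Abreu's equation to a static Fokker-Planck equation for matrix-valued measures. We also construct a smooth projective toric threefold that has no extremal metric in any Kähler class.
\end{abstract}

\begin{otherlanguage}{french}
\begin{abstract}
L'ensemble des classes de Kähler contenant une métrique extrémale n'est pas toujours semi-algébrique. Nous construisons une variété torique projective lisse de dimension trois sur laquelle un mur de K-stabilité est donné par un logarithme, et une autre qui ne porte aucune métrique extrémale.
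\end{abstract}
\end{otherlanguage}

\noindent\textit{2020 Mathematics Subject Classification:} 32Q26; 53C55; 14M25; 49Q22.

\section{Introduction}
\subsection{Statement of the problem}
Given a complex projective manifold $X$, let $\cK(X)$ be its Kähler cone. Let $\cE(X)\subset\cK(X)$ be the set of classes that contain an extremal metric in the sense of Calabi. Let $\cE_0(X)\subset\cE(X)$ be the set of classes that contain a constant scalar curvature Kähler (cscK) metric. LeBrun and Simanca \cite{LS} proved that $\cE(X)$ is open.

For a single polarization, the existence of a cscK metric is now characterized by a uniform version of K-stability (see Trusiani \cite{Tru} and the references therein). Liu \cite{Liu} showed that K-polystability is not sufficient, using a polynomial with an irrational double root as proposed in \cite{ACGT}. The uniform criterion involves infinitely many degenerations, and it says little about the shape of $\cE(X)$ and $\cE_0(X)$. We consider two basic questions about these sets.

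\begin{enumerate}[label=(Q\arabic*)]
\item \emph{Are $\cE(X)$ and $\cE_0(X)$ semialgebraic?} In other words, is existence on a fixed manifold decided by finitely many polynomial conditions on the class?
\item \emph{Is $\cE(X)$ nonempty for every projective toric manifold $X$?}
\end{enumerate}

A positive answer to (Q1) is suggested by geometric invariant theory, where stability changes across finitely many linear walls \cite{DH}. For log Fano pairs with varying coefficients and volume bounded from below, Y.~Liu and Zhou \cite{LZ} proved that the K-semistable domains are semialgebraic. For the admissible classes of \cite{ACGT}, existence is equivalent to the positivity of one polynomial. On a toric surface with vanishing Futaki invariant, it is enough to test maxima of two affine functions \cite{Don02,Don09,WZ}, so $\cE_0(X)$ is semialgebraic for every toric surface.

The answer to (Q2) is positive for toric surfaces \cite{APS,WZ} and for Bott manifolds of any dimension \cite{BCT}. Levine \cite{Lev} found manifolds with $\cE(X)=\emptyset$, but his obstruction is the lack of compact subgroups of automorphisms, so it does not apply to toric manifolds. The toric nonexistence results of Donaldson \cite{Don02} and of Hwang, Sato and Yotsutani \cite{HSY} concern particular classes.

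To our knowledge, both questions were open. We answer both in the negative.

Our approach to (Q1) comes from weak optimal transport. Bulanyi \cite{Bul} reduced a dynamic transport problem to the static Fokker-Planck equation
\begin{equation}\label{FP}
\tr\Bigl(\frac12\nabla^2\lambda\Bigr)=\nu-\mu .
\end{equation}
Here $\lambda$ is a measure with values in the nonnegative symmetric matrices, and it may be singular or degenerate. He showed that \eqref{FP} is solvable exactly when $\mu$ and $\nu$ are in convex order, and that the problem can be split into independent pieces along a transport plan. Abreu's equation for an extremal toric metric has the form \eqref{FP}, with $\lambda$ proportional to the inverse Hessian of a convex function. We drop this last requirement. We then prescribe a solution of rank one on a region bounded by two arcs of hyperbolas, and build a polytope around it. Integration along the hyperbolas produces a logarithm.

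Convex order was used in toric K-stability by Székelyhidi \cite[Chapter~4]{Sze}. Positive definite solutions of the linear equation appear in \cite{Don02,Leg}. The cells into which we split the problem are modelled on the convex pavings of martingale transport \cite{DT}.

\subsection{Main results}
In Theorem~\ref{thm wall}, we construct a smooth projective toric threefold $X$ and a semialgebraic map $\alpha:[\frac32,2]\times[0,1]\to\cK(X)$ such that
\[
\alpha(s,t)\in\cE_0(X)\iff\alpha(s,t)\in\cE(X)\iff t>\log s .
\]
The class $\alpha(s,t)$ is unstable for $t<\log s$. On the wall $t=\log s$, the only obstruction is a convex function that is not piecewise affine. In Corollary~\ref{cor wall}, we deduce that (Q1) has a negative answer in every dimension $d\ge3$. The same holds for any notion of stability lying between the existence of a cscK metric and semistability. Moreover, no semialgebraic condition decides which ample line bundles carry an extremal metric.

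In Theorem~\ref{thm empty}, we construct, in every dimension $d\geq3$, a smooth projective toric variety all of whose Kähler classes are relatively K-unstable. It has no extremal metric, which answers (Q2).

By the results on surfaces recalled above, three is the lowest dimension in which a toric manifold can have $\cE_0(X)$ not semialgebraic, or $\cE(X)$ empty. Both constructions take an integer parameter sufficiently large, and we do not estimate the Picard numbers.

\subsection{Structure of the paper}
Section~\ref{sec prelim} recalls the existence criterion for extremal toric metrics and constructs polygons whose boundary measure is nearly atomic. Section~\ref{sec wall} contains the proof of Theorem~\ref{thm wall}. Section~\ref{sec empty}, which is independent of Section~\ref{sec wall}, contains the proof of Theorem~\ref{thm empty}.

\section{Preliminaries}\label{sec prelim}
\subsection{Conventions and Notation}
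\textit{Conventions:} a lattice $N\subset\Q^d$ of rank $d$ is always given. A polytope is a compact set $P=\{x\in\R^d: u_j\cdot x\le c_j\}$ with nonempty interior. The $u_j\in N$ are the primitive outer normals of its facets, and the real numbers $c_j$ are its \emph{support numbers}. If a vertex lies on exactly $d$ facets, its \emph{index} is the index in $N$ of the subgroup generated by their normals. The polytope is \emph{Delzant} if every vertex is of this kind and has index $1$.

Suppose that $x\mapsto v\cdot x$ attains its maximum $c$ on $P$ exactly along a given face. To \emph{cut off} this face with normal $v$ at depth $\delta>0$ means to intersect $P$ with $\{v\cdot x\le c-\delta\}$.

The Kähler classes of a smooth projective toric variety correspond, up to translation, to the polytopes having its fan as normal fan. The class depends linearly on the support numbers, and we normalize it so that rational support numbers give rational classes.

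We use the standard properties of semialgebraic sets \cite{vdD}. In particular, a semialgebraic family of nonempty sets has a semialgebraic selection.

\medskip
\noindent\textit{Notation:} $|E|$ is the Lebesgue measure of $E$, $\cH^r$ is the $r$-dimensional Hausdorff measure, and $\tau_+=\max\{\tau,0\}$. The boundary measure $\sigma_P$ equals $|u_j|^{-1}\cH^{d-1}$ on the facet with normal $u_j$. Let $P^*$ be the union of the interior of $P$ and the relative interiors of its facets. We write $\cC(P)$ for the set of continuous convex functions on $P^*$ that are $\sigma_P$-integrable. Such functions are also integrable on $P$.

\subsection{Donaldson's functional}
For a polytope $P$, set
\[
\cL_P(f)=\int_{\partial P}f\,d\sigma_P-\int_P A_Pf\,dx,
\]
where $A_P$ is the unique affine function for which $\cL_P$ vanishes on affine functions. The Futaki invariant vanishes exactly when $A_P$ is constant. If $\pi_P$ is the orthogonal projection of $L^2(P)$ onto the affine functions, then
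\begin{equation}\label{proj}
\cL_P(f)=\int_{\partial P}(f-\pi_Pf)\,d\sigma_P .
\end{equation}

We call $P$ \emph{semistable} if $\cL_P(f)\ge0$ for every convex $f:\R^d\to\R$, and \emph{unstable} otherwise. This is relative K-semistability for toric degenerations. For a toric manifold $X$, let $\cS(X)$ be the set of classes with a semistable polytope. It is closed in $\cK(X)$.

We shall use the following known criterion.

\begin{theorem}\label{criterion}
Let $P$ be a Delzant polytope and $\alpha$ the corresponding Kähler class.
\begin{enumerate}
\item If $\alpha$ contains an extremal metric, then $\cL_P(f)>0$ for every convex $f:\R^d\to\R$ that is not affine on $P$.
\item If $A_P$ is constant and $\cL_P(f)>0$ for every nonaffine $f\in\cC(P)$, then $\alpha$ contains a cscK metric.
\end{enumerate}
\end{theorem}

For (i), the metric can be taken torus invariant by \cite{Cal}, and the conclusion follows from \cite{Don02,CLS}. The hypothesis of (ii) implies uniform stability by \cite[Proposition~5.2.2]{Don02}, and existence then follows from the work of Chen and Cheng \cite{CC}. See \cite{Apo} for an account. In particular, $\cE_0(X)\subset\cE(X)\subset\cS(X)$.

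\begin{rem}\label{rem product}
If $\Delta$ is a standard simplex, then $A_{P\times\Delta}=A_P+A_\Delta$. Hence $\cL_{P\times\Delta}(f)=|\Delta|\,\cL_P(f)$ whenever $f$ depends only on the first factor. Thus, taking a product with a projective space preserves instability. It also preserves the existence of a cscK metric.
\end{rem}

\begin{rem}
Let $\nu$ and $\mu$ be the positive and negative parts of $\sigma_P-A_P\mathbf 1_P\,dx$, normalized to have mass one. By \cite{Bul}, $P$ is semistable if and only if \eqref{FP} has a solution. Solutions of \eqref{FP} can be added, so one may split the signed measure into pieces and treat each piece separately. This is how we proceed in Section~\ref{sec wall}, where each piece is handled directly.
\end{rem}

\subsection{Polygons with nearly atomic boundary measure}
An edge with a long normal carries little boundary measure. Donaldson \cite[Section~7]{Don02} used this fact to produce unstable polygons. We need the following version.

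\begin{lemma}\label{polygon}
Let $K_0\subset\R^2$ be a convex polygon with rational vertices. For each vertex $p$, fix a primitive vector $z_p\in\Z^2$ in the interior of its outer normal cone. Let $\cB$ be a compact box of positive weights $a=(a_p)_p$. For an integer $n$, set $\eta=n^{-2}$ and take $N=2\eta\Z^2$.

For $n$ large, there are Delzant polygons $K=K_n(a)$, $a\in\cB$, with a common normal fan, whose support numbers are affine functions of $a$ with rational coefficients. Uniformly in $a$, they have the following properties.
\begin{enumerate}
\item The Hausdorff distance from $K$ to $K_0$ is $O(\eta)$.
\item Consider the chord of $K_0$ that is orthogonal to $z_p$, has length $2\eta a_p|z_p|$ and cuts off $p$. The polygon $K$ has an edge $e_p$ with normal $2\eta z_p$ whose endpoints lie within $O(n^{-3})$ of those of this chord. In particular, $\sigma_K(e_p)\to a_p$.
\item The other edges have total $\sigma_K$-measure $O(1/n)$. Moreover, $\cH^1\le Cn\,\sigma_K$ on $\partial K$, with $C$ independent of $n$.
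\end{enumerate}
\end{lemma}

\begin{proof}
Write each defining inequality of $K_0$ as $z\cdot x\le c$ with $z\in\Z^2$ primitive, and choose $z'\in\Z^2$ with $\det(z,z')=1$. Replace the inequality by $(n^3z+z')\cdot x\le n^3c$. The vector $n^3z+z'$ is primitive, and the vertices move by $O(n^{-3})$. On the new edges, the density $(2\eta|n^3z+z'|)^{-1}$ is of order $1/n$. Next, cut off the vertex near $p$ in the direction $z_p$, so that the new edge has length $2\eta a_p|z_p|$.

Suppose that the edges at some vertex have primitive integer normal vectors $z,\tilde z$ with $|\det(z,\tilde z)|>1$. By Pick's formula, the triangle with vertices $0,z,\tilde z$ contains a further primitive vector. Cutting off the vertex in that direction creates two vertices of smaller index. The new normal is no longer than the longer of the two old ones. After finitely many such cuts, the polygon is Delzant. We take their depths rational, independent of $a$, and so small that the total length added or removed is less than $n^{-3}$. The three properties follow.
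\end{proof}

\section{A transcendental wall}\label{sec wall}
In this section, $n$ is a large integer, $\eta=n^{-2}$ and $\eps=\eta/8$. Constants $C$ do not depend on $n$. All estimates as $n\to\infty$ are uniform in the parameters $a$, $s$, $t$ introduced below.

\subsection{The polytopes}
Let
\[
K_0=\{x\in\R^2:\ |x_1|+|x_2|\le5,\ \ |x_1|+3|x_2|\le9,\ \ 3|x_1|+|x_2|\le13\}.
\]
Its twelve vertices, and the vectors that we attach to them, are
\[
\begin{array}{c|cccc}
p&(\pm4,\pm1)&(\pm\frac{13}3,0)&(\pm3,\pm2)&(0,\pm3)\\[2pt]\hline
z_p&(\pm2,\pm1)&(\pm1,0)&(\pm1,\pm2)&(0,\pm1)
\end{array}
\]
with matching signs. Let $T_1,T_2,T_3,T_4$ be the triangles cut from $K_0$ by $x_1\ge4$, $x_1\le-4$, $x_2\ge2$ and $x_2\le-2$. Each $p$ is a vertex of exactly one $T_i$, and we set $a_p^0=|T_i|/6$. This number is $1/18$ for $i=1,2$ and $1/2$ for $i=3,4$.

Let $K=K_n(a)$ be given by Lemma~\ref{polygon} for the box
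\[
\cB=\{a:\ |a_p-a_p^0|\le a_p^0/10\ \text{ for all }p\}.
\]
Let $E_1,E_2,E_3,E_4$ be the polygons cut from $K$ by $x_1\ge4$, $x_1\le-4$, $x_2\ge2-\eps$ and $x_2\le-2+\eps$.

By Lemma~\ref{polygon}(ii), up to errors $O(n^{-3})$, the edge $e_p$ spans the range $|x_1-4|\le\eta a_p$ if $p=(4,1)$. It spans $|x_2-2|\le\eta a_p$ if $p=(3,2)$, and $|x_1|\le\eta a_p$ if $p=(0,3)$. The other signs are symmetric. Consequently,
\begin{equation}\label{lines}
\begin{gathered}
\text{the lines } x_1=\pm4,\quad x_2=\pm2,\quad x_2=\pm(2-\eps),\quad x_1=\pm2\eps\ \text{ meet }\partial K\\
\text{only on edges $e_p$, at distance at least $\eta/C$ from their endpoints.}
\end{gathered}
\end{equation}

In $\R^3$, with coordinates $(x,y)$, we use the lattice
\[
N=\{(\eta j_1,\eta j_2,k):\ j_1,j_2,k\in\Z,\ \ j_1\equiv j_2\equiv k\ (\mathrm{mod}\ 2)\}.
\]
It has covolume $4\eta^2$, is invariant under $k\mapsto-k$, and meets $\{k=0\}$ in $2\eta\Z^2$. Finally, define the convex function
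\[
g(x)=3+x_2+(|x_1|-4)_++\max\bigl\{|x_1|+(|x_2|-2)_+,\ \eps,\ |x_2|-2+2\eps\bigr\}.
\]
We have $g\ge1$ everywhere, and $g=3+x_2+\max\{|x_1|,\eps\}$ on $K\setminus\bigcup_iE_i$.

\begin{prop}\label{polytopes}
For $n$ large, there are Delzant polytopes
\[
P=P(a)=\{(x,y):\ x\in K,\ |y|\le h(x)\},\qquad a\in\cB,
\]
with a common normal fan, whose support numbers are affine functions of $a$ with rational coefficients. Let $k(x)$ be the last coordinate of the normal of the upper facet over $x$, defined for almost every $x\in K$. Then the following assertions hold.
\begin{enumerate}
\item We have $k\in\{1,2\}$ and $1-C\eta\le h<1$.
\item On $K\setminus\bigcup_iE_i$, we have $h=1-\eta g$. There, $k=2$ if $|x_1|<\eps$ and $k=1$ if $|x_1|>\eps$.
\item The area of $E_i\cap\{k=1\}$ tends to $0$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with $h=1-\eta g$. By symmetry, we only examine the upper half of the polytope. Over a region where $\nabla g=j\in\Z^2$, the primitive normal is $k(\eta j,1)$. Here $k=1$ if both entries of $j$ are odd, and $k=2$ otherwise. The gradients that occur on $K$ are
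\[
(\pm1,1)\quad\text{with }k=1,\qquad
(0,1),\ (\pm2,1),\ (0,2),\ (\pm1,2),\ (0,0),\ (\pm1,0)\quad\text{with }k=2 .
\]
The facet with gradient $(0,1)$ lies over $[-\eps,\eps]\times[-2+\eps,2-\eps]$. Every other facet with $k=2$ lies over a single $E_i$. Assertions (i)--(iii) hold for this polytope. By \eqref{lines}, its combinatorial type does not depend on $a$, and its vertices are of three kinds.

\emph{Vertices over the interior of $K$.} They lie over $(\pm\eps,\pm(2-\eps))$ and $(\pm2\eps,\pm2)$. At each of them, three gradients meet. They span a triangle of area $1/2$, and the values of $k$ are $1,2,2$. The determinant of the normals is $\pm4\eta^2$, so the index is $1$.

\emph{Vertices over a point where a crease of $g$ meets an edge $e_p$.} Let $j,j'$ be the two gradients and $k,k'$ the corresponding values. The index is $\frac12kk'|\det(j-j',z_p)|$, and the determinant is $\pm1$ in every case. Hence the index is $1$ on the creases $x_1=\pm4$ and $x_2=\pm2$. It is $2$ on the creases $x_1=\pm2\eps$.

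\emph{Vertices over a vertex of $K$.} Since $K$ is Delzant, the index is $k$.

Thus every vertex has index $1$ or $2$. Those of index $2$ lie over $\{|x_1|>4\}\cup\{|x_2|>2\}$, and the last coordinates of their normals $u_1,u_2,u_3$ are $2,0,0$ or $2,2,0$. At such a vertex, there is a set $I\subset\{1,2,3\}$ with at least two elements such that
\[
v=\frac12\sum_{i\in I}u_i\in N .
\]
The last coordinate of $v$ is not $0$, because $K$ is Delzant. So it is $1$ or $2$.

The facets indexed by $I$ meet in a vertex or an edge. All vertices of this face have index $2$, and the face lies over a single $E_i$. Cut it off with normal $v$ at a small depth. The normals at each new vertex are those of an old one, with some $u_i$, $i\in I$, replaced by $v$. Its index is therefore $1$.

We repeat this until no vertex of index $2$ remains, and we make the mirror cuts in $\{y<0\}$. If the depths are rational, independent of $a$ and small enough, all the stated properties are preserved.
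\end{proof}

\subsection{Reduction to the plane}
Put
\[
\cL(f)=\int_{\partial P}f\,d\sigma_P-\int_Pf\,dx\,dy .
\]
We shall choose $a$ so that $A_P=1$, and then $\cL=\cL_P$. On an upper or lower facet, $d\sigma_P=dx/k$. On a vertical facet, $d\sigma_P=d\sigma_K\,dy$. Hence, for functions of $x$ alone,
\begin{equation}\label{defm}
\cL(\varphi)=2\int_K\varphi\,dm,\qquad\text{where}\quad m=\rho\,dx+h\,\sigma_K,\quad\rho=\frac1k-h .
\end{equation}
We extend $\rho$ and $m$ by zero outside $K$. By Proposition~\ref{polytopes},
\begin{equation}\label{rholimit}
\rho\ge-\frac12,\qquad \rho\to-\frac12\sum_{i=1}^4\mathbf 1_{T_i}\quad\text{in }L^1(\R^2).
\end{equation}

The next lemma applies an argument of Zhou and Zhu \cite{ZZ} on each vertical segment.

\begin{lemma}\label{reduction}
Let $f\in\cC(P)$ and $\varphi=f(\cdot,0)$. Then $\varphi\in\cC(K)$ and
\[
\cL(f)\ge2\int_K\varphi\,dm .
\]
Equality holds if and only if $f(x,y)=\varphi(x)+\xi y$ for a constant $\xi$.
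\end{lemma}

\begin{proof}
Set $G(x,y)=\frac12(f(x,y)+f(x,-y))-\varphi(x)$. By convexity, $G\ge0$. Since $\varphi$ is bounded below, this gives $\varphi\in\cC(K)$. By the symmetry of $P$, we have $\cL(f)=\cL(\varphi)+\cL(G)$.

The function $G(x,\cdot)$ is even and convex, and vanishes at $0$. So $\int_0^hG(x,y)\,dy\le\frac h2G(x,h)$. Discarding the vertical facets, we obtain
\[
\cL(G)\ge2\int_K\Bigl(\frac1k-\frac h2\Bigr)G(x,h(x))\,dx .
\]
The factor in parentheses is positive by Proposition~\ref{polytopes}(i). Therefore $\cL(G)\ge0$, with equality only if $G=0$.

If $G=0$, then $f$ is affine in $y$, say $f=\varphi(x)+\xi(x)y$. The distributional Hessian of $f$ is a nonnegative matrix of measures whose $yy$ entry is zero. Its mixed entries $\nabla\xi$ must then vanish, so $\xi$ is constant. The converse is clear.
\end{proof}

\subsection{A solution of rank one}
For $|x_2|\le2$, put
\begin{equation}\label{defw}
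u=x_2+3,\qquad\beta=\frac18-\eps^2,\qquad w(x_2)=\sqrt{u^2+\beta}-u,\qquad\text{so that}\quad w^2+2uw=\beta .
\end{equation}
The function $w$ is strictly convex and decreasing. It satisfies $|w'|<1$ and, for $n$ large, $\eps<w<1/16$. The set
\[
S=\{x:\ |x_2|\le2-\eps,\ |x_1|\le w(x_2)\}
\]
lies in the interior of $K$. We call its maximal horizontal segments \emph{chords}. Almost everywhere on $S$,
\begin{equation}\label{rhoS}
\rho=\eta\bigl(u+\max\{|x_1|,\eps\}\bigr)-\tfrac12\mathbf 1_{\{|x_1|<\eps\}} .
\end{equation}
The width $w$ was chosen so that each half of a chord has mass zero:
\begin{equation}\label{half}
\int_0^{w}\rho\,dx_1=\frac\eta2\bigl(w^2+2uw+\eps^2\bigr)-\frac\eps2=0 .
\end{equation}
Define $F=0$ outside $S$, and
\[
F(x)=\int_{|x_1|}^{w(x_2)}(\tau-|x_1|)\,\rho(\tau,x_2)\,d\tau\qquad\text{for }x\in S .
\]

\begin{lemma}\label{rankone}
The measure $\lambda=\operatorname{diag}(2F,0)\,dx$ is nonnegative and solves
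\[
\tr\Bigl(\frac12\nabla^2\lambda\Bigr)=\mathbf 1_S\,m .
\]
For every $\varphi\in\cC(K)$, we have $\int_S\varphi\,dm\ge0$. Equality holds if and only if $\varphi$ is affine on every chord.
\end{lemma}

\begin{proof}
By \eqref{rhoS}, $\rho$ is negative for $|x_1|<\eps$ and positive on the rest of each chord. In view of \eqref{half}, the derivative $\partial_1F=-\int_{x_1}^w\rho\,d\tau$ is negative for $0<x_1<w$ and vanishes at both ends. Thus $F(\cdot,x_2)$ is of class $C^{1,1}$ on $\R$, is positive on $(-w,w)$, and has second derivative $\mathbf 1_S\rho$.

On each chord, $\int\varphi\rho\,dx_1$ is therefore the integral of $F(\cdot,x_2)$ against the nonnegative measure $\partial_1^2\varphi(\cdot,x_2)$. It remains to integrate in $x_2$ and to use the continuity of $\varphi$.
\end{proof}

\subsection{The four outer cells}
For $s\in[\frac32,2]$, define $\zeta_-<\zeta_+$ by
\[
w(\zeta_-)=\frac1{32},\qquad w(\zeta_+)=\frac1{32s}.
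\]
By \eqref{defw},
\[
\zeta_-=16\beta-\frac1{64}-3,\qquad\zeta_+=16\beta s-\frac1{64s}-3 .
\]
For $n$ large, these numbers are within $1/50$ of $-1$ and $2s-3$, respectively.

Let $W:\R\to\R$ be the continuous function that equals $w$ on $[\zeta_-,\zeta_+]$, is affine on each of the two remaining half-lines, and satisfies $W(\pm2)=4$. Its two outer slopes exceed $1$ in absolute value. Hence $W$ is convex, and $W\ge w$ on $[-2,2]$. Consider the convex function
\[
f_s(x)=\max\{|x_1|,W(x_2)\}.
\]
It is affine on each of the cells
\begin{align*}
Z_1&=\{x_1\ge W(x_2)\},& Z_3&=\{|x_1|\le W(x_2),\ x_2\ge\zeta_+\},\\
Z_2&=\{x_1\le-W(x_2)\},& Z_4&=\{|x_1|\le W(x_2),\ x_2\le\zeta_-\}.
\end{align*}
The rest of the plane is covered by $Z_0=S\cap\{\zeta_-\le x_2\le\zeta_+\}$, where $f_s=w(x_2)$. In particular, $f_s$ is not piecewise affine, and it is constant on every chord of $S$.

The boundaries of the cells meet $\partial K$ in finitely many points, so they are $|m|$-negligible. Up to negligible sets, $S$ does not meet $Z_1\cup Z_2$, and it meets $Z_3$ and $Z_4$ in unions of chords. By \eqref{half} and the evenness of $\rho$ on chords,
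\begin{equation}\label{removeS}
\int_{Z_i\setminus S}\ell\,dm=\int_{Z_i}\ell\,dm\qquad\text{for affine }\ell,\quad i=1,\dots,4 .
\end{equation}

We have $W<3$ on $[-1,1]$ and $W\ge4$ outside $(-2,2)$. Thus $Z_i$ contains a fixed neighbourhood of $T_i$. For $n$ large, it contains $E_i$ and the three edges $e_p$ attached to the vertices of $T_i$. Let $o_i$ be the centroid of $T_i$.

\begin{lemma}\label{cells}
Let $n$ be large, $i\in\{1,\dots,4\}$, and let $\psi\in\cC(K)$ satisfy $\psi\ge\psi(o_i)=0$. Then
\[
\int_{Z_i\setminus S}\psi\,dm\ge0 .
\]
Equality holds only if $\psi=0$ on $Z_i\cap K^*$.
\end{lemma}

\begin{proof}
Put $B=\int_{\partial K\cap Z_i}\psi h\,d\sigma_K$. We claim that
\begin{equation}\label{claimB}
\frac12\int_{E_i}\psi\,dx\le\frac34B .
\end{equation}
In the following estimates, the terms $o(1)$ do not depend on $\psi$.

For each vertex $p$ of $T_i$, let $p'$ be the midpoint of $e_p$. Let $T'$ be the triangle spanned by these three points. By Jensen's inequality on the edges $e_p$, and since $a_p\ge\frac3{20}|T_i|$,
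\[
B\ge\Bigl(\frac3{20}-o(1)\Bigr)|T_i|\sum_p\psi(p').
\]
Divide $T'$ into three triangles with common vertex $o_i$. Their areas tend to $|T_i|/3$. On each of them, $\psi$ lies below its affine interpolant. Hence
\begin{equation}\label{inner}
\frac12\int_{T'}\psi\,dx\le\Bigl(\frac19+o(1)\Bigr)|T_i|\sum_p\psi(p')\le\Bigl(\frac{20}{27}+o(1)\Bigr)B .
\end{equation}

Both $E_i$ and $T'$ are within Hausdorff distance $O(\eta)$ of $T_i$. So $T'$ contains the image of $E_i$ under the homothety with centre $o_i$ and ratio $1-C\eta$. The function $\psi$ is nondecreasing along rays from $o_i$. Integration along these rays gives
\[
\int_{E_i\setminus T'}\psi\,dx\le C\eta\int_{\partial E_i}\psi\,d\cH^1 .
\]
By Lemma~\ref{polygon}(iii), the part of the last integral that lies on $\partial K$ is at most $CnB$. The rest of $\partial E_i$ is a segment. By \eqref{lines}, each endpoint of this segment is the centre of a piece of some $e_p$ of $\sigma_K$-measure at least $1/C$. Jensen's inequality gives $\psi\le CB$ at both endpoints, and hence on the whole segment. Therefore
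\[
\int_{E_i\setminus T'}\psi\,dx\le C\eta nB=\frac{CB}n .
\]
Since $20/27<3/4$, this estimate and \eqref{inner} prove \eqref{claimB}.

As $\rho\ge-1/2$, we obtain
\[
\int_{Z_i\setminus S}\psi\,dm\ge\frac B4+\int_{(Z_i\cap K)\setminus(S\cup E_i)}\psi\rho\,dx .
\]
In the last integral, $\rho=\eta g>0$. This proves the inequality.

In the case of equality, both terms on the right vanish. By \eqref{claimB}, $\psi$ then vanishes on $(Z_i\cap K^*)\setminus S$. It vanishes at both ends of each chord contained in $Z_i$, and by convexity on the whole chord.
\end{proof}

\subsection{Balancing the cells}
The first moment of the right half of $Z_0$ is
\[
J(s)=\int_{\zeta_-}^{\zeta_+}\int_0^{w(x_2)}x_1\,\rho\,dx_1\,dx_2 .
\]
By \eqref{rhoS} and the relation $u=(\beta-w^2)/(2w)$, the inner integral equals
\[
\eta\Bigl(\frac{uw^2}2+\frac{w^3}3\Bigr)+c_0=\eta\Bigl(\frac{\beta w}4+\frac{w^3}{12}\Bigr)+c_0,\qquad c_0=\frac{\eta\eps^3}6-\frac{\eps^2}4 .
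\]
Take $w$ as the variable, with $dx_2=-\frac12(1+\beta w^{-2})\,dw$. Then
\[
J(s)=\frac12\int_{1/(32s)}^{1/32}\Bigl(\frac{\eta\beta w}4+\frac{\eta w^3}{12}+c_0\Bigr)\Bigl(1+\frac\beta{w^2}\Bigr)dw .
\]
The integrand has a nonzero term in $w^{-1}$. Consequently,
\begin{equation}\label{log}
J(s)=\gamma\log s+J_0(s),\qquad\gamma=\frac{\eta\beta^2}8>0 ,
\end{equation}
where $J_0$ is a rational function with rational coefficients. Both $\gamma$ and $J_0$ are $O(\eta)$.

Set $\theta_1=1$, $\theta_2=-1$ and $\theta_3=\theta_4=0$.

\begin{lemma}\label{balance}
For $n$ large, there is a map $a:[\frac32,2]\times[0,1]\to\cB$, semialgebraic over $\Q$, such that the measure $m$ of the polytope $P(a(s,t))$ satisfies
\begin{equation}\label{moments}
\int_{Z_i}\ell\,dm=\theta_i\,\gamma\,(t-\log s)\,\partial_1\ell\qquad\text{for affine }\ell,\quad i=1,\dots,4 .
\end{equation}
\end{lemma}

\begin{proof}
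Let $\widehat Z_1$ be the union of $Z_1$ and the right half of $Z_0$. Let $\widehat Z_2$ be the union of $Z_2$ and the left half of $Z_0$. Put $\widehat Z_3=Z_3$ and $\widehat Z_4=Z_4$. These four regions are polygonal. By \eqref{half},
\[
\int_{\widehat Z_i}\ell\,dm=\int_{Z_i}\ell\,dm+\theta_iJ(s)\,\partial_1\ell\qquad\text{for affine }\ell .
\]
For a vertex $p$ of $T_i$, let $\ell_p$ be the affine function equal to $1$ at $p$ and to $0$ at the other two vertices. By \eqref{log}, condition \eqref{moments} is equivalent to the twelve equations
\[
\Psi_p(a,s,t):=\int_{\widehat Z_i}\ell_p\,dm-\theta_i\bigl(J_0(s)+\gamma t\bigr)\partial_1\ell_p=0 .
\]

These equations contain no logarithm. They involve integrals of polynomials over polygons and segments that depend semialgebraically on $(a,s)$. Thus $\Psi$ is semialgebraic over $\Q$. It is continuous in $a$, because the boundaries of the regions $\widehat Z_i$ contain no edge of $K$.

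By Lemma~\ref{polygon} and \eqref{rholimit},
\[
\Psi_p(a,s,t)=a_p-\frac12\int_{T_i}\ell_p\,dx+o(1)=a_p-a_p^0+o(1).
\]
For $n$ large and every $(s,t)$, the map $a\mapsto a-\Psi(a,s,t)$ therefore sends $\cB$ into itself. Brouwer's theorem gives a zero of $\Psi(\cdot,s,t)$. A semialgebraic selection of these zeros is the required map.
\end{proof}

\subsection{Existence versus nonexistence}
We now fix $n$ so large that all the preceding statements hold.

\begin{theorem}\label{thm wall}
There exist a smooth projective toric threefold $X$ and a map
\[
\alpha:[\tfrac32,2]\times[0,1]\to\cK(X),
\]
semialgebraic over $\Q$, such that every $\alpha(s,t)$ has vanishing Futaki invariant and the following assertions hold.
\begin{enumerate}
\item If $t>\log s$, then $\alpha(s,t)$ contains a cscK metric.
\item If $t=\log s$, then $\alpha(s,t)$ is semistable and contains no extremal metric. On its polytope $P$, the zeros of $\cL_P$ in $\cC(P)$ are exactly the functions $cf_s+\ell$, with $c\ge0$ and $\ell$ affine.
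\item If $t<\log s$, then $\alpha(s,t)$ is unstable and contains no extremal metric.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X$ be given by the fan of Proposition~\ref{polytopes}, and let $\alpha(s,t)$ be the class of $P=P(a(s,t))$. Write $\kappa=\gamma(t-\log s)$.

\emph{Step 1.} An affine function has integral zero against $m$ on $Z_0$. By \eqref{moments}, its integrals over $Z_1,\dots,Z_4$ add up to zero. Since also $\cL(y)=0$, the functional $\cL$ vanishes on affine functions. Thus $A_P=1$ and $\cL_P=\cL$.

The function $f_s$ is constant on chords, equals $x_1$ on $Z_1$, and equals $-x_1$ on $Z_2$. Hence \eqref{defm}, \eqref{half} and \eqref{moments} give
\begin{equation}\label{value}
\cL_P(f_s)=4\kappa .
\end{equation}
This proves (iii). By Theorem~\ref{criterion}(i), it also proves the nonexistence assertion in (ii).

\emph{Step 2.} Assume that $\kappa\ge0$, and let $\varphi\in\cC(K)$. Let $\ell_i$ be an affine function supporting $\varphi$ at $o_i$. By \eqref{removeS} and \eqref{moments},
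\begin{equation}\label{split}
\int_K\varphi\,dm=\int_S\varphi\,dm+\sum_{i=1}^4\int_{Z_i\setminus S}(\varphi-\ell_i)\,dm+\kappa\,(\partial_1\ell_1-\partial_1\ell_2).
\end{equation}
The integrals on the right are nonnegative by Lemmas~\ref{rankone} and~\ref{cells}. The points $o_2$ and $o_1$ lie on the $x_1$-axis, with $o_2$ to the left of $o_1$. By convexity, $\partial_1\ell_1\ge\partial_1\ell_2$. Thus \eqref{split} is nonnegative. Lemma~\ref{reduction} then gives $\cL_P\ge0$ on $\cC(P)$.

\emph{Step 3.} Assume that $\kappa\geq0$, and let $f\in\cC(P)$ satisfy $\cL_P(f)=0$. By Lemma~\ref{reduction}, $f=\varphi(x)+\xi y$, and all the terms in \eqref{split} vanish. So $\varphi=\ell_i$ on $Z_i\cap K^*$, and $\varphi$ is affine on every chord.

Subtracting $\frac12(\ell_1+\ell_2)$, we may assume that
\[
\ell_1=-\ell_2=cx_1+b(x_2),
\]
where $c\ge0$ and $b$ is affine. Interpolation along the chords gives
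\[
\varphi(x)=c\,w(x_2)+x_1\frac{b(x_2)}{w(x_2)}\qquad\text{on }Z_0 .
\]
This function is convex and satisfies $\partial_1^2\varphi=0$, so $\partial_1\partial_2\varphi=0$. Hence $b/w$ is constant. Since $w$ is not affine, $b=0$. We have shown that $\varphi=cf_s$ on $(Z_0\cup Z_1\cup Z_2)\cap K^*$.

For $i=3,4$, both $\varphi$ and $cf_s$ are affine on $Z_i\cap K^*$. They agree on $\partial Z_i\cap K^*$, which is not contained in a line. Therefore $\varphi=cf_s$ on all of $K^*$.

Together with \eqref{value}, this proves (ii). If $\kappa>0$, then \eqref{value} forces $c=0$, so $f$ is affine. Theorem~\ref{criterion}(ii) now gives (i).
\end{proof}

\begin{cor}\label{cor wall}
For every $d\ge3$, there is a smooth projective toric variety $Y$ of dimension $d$ with the following properties.
\begin{enumerate}
\item No semialgebraic set $\mathcal A$ satisfies $\cE_0(Y)\subset\mathcal A\subset\cS(Y)$. In particular, none of the sets $\cE_0(Y)$, $\cE(Y)$, $\cS(Y)$ is semialgebraic.
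\item No semialgebraic subset of $H^2(Y,\R)$ has the same rational points as $\cE(Y)$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $Y=X\times\mathbb P^{d-3}$, and add to $\alpha(s,t)$ a fixed Kähler class of the second factor. Let $\mathcal A$ be as in (i). Its preimage under this family is semialgebraic. By Theorem~\ref{thm wall} and Remark~\ref{rem product}, the preimage lies between $\{t>\log s\}$ and $\{t\ge\log s\}$. Its boundary relative to the rectangle is then the graph of the logarithm, which is not semialgebraic. This proves (i).

Suppose that a semialgebraic set $\mathcal A$ has the same rational points as $\cE(Y)$. The set $\cE(Y)$ is open \cite{LS}, and the boundary of $\mathcal A$ is nowhere dense. Hence $\overline{\cE(Y)}$ is the closure of the interior of $\mathcal A$, and it is semialgebraic. Its intersection with the polyhedral cone $\cK(Y)$ lies between $\cE_0(Y)$ and $\cS(Y)$, which contradicts (i).
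\end{proof}

\begin{rem}
The path $t\mapsto\alpha(2,t)$ is semialgebraic over $\Q$, so it is real analytic away from finitely many algebraic values of $t$. It enters $\cE_0(X)$ at the transcendental time $t=\log2$.
\end{rem}

\begin{rem}
Fix an integer $r$. The classes on $X$ for which $\cL_P$ is nonnegative on all maxima of $r$ affine functions form a semialgebraic set. By Corollary~\ref{cor wall}, this set is strictly larger than $\cS(X)$. So, on this single threefold, no bound on the number of affine pieces suffices to detect instability.
\end{rem}

\section{A toric threefold without extremal metrics}\label{sec empty}
We now use the lattices $\Z^2$ and $\Z^3$. We construct an unstable pyramid, and then smooth fans all of whose polytopes are close to this pyramid up to translation and dilation.

\subsection{An unstable pyramid}
\begin{lemma}\label{badpolygon}
There is a Delzant polygon $Q$ with integral vertices such that the function $\varphi(x)=|x_1|-\pi_Q(|x_1|)$ satisfies
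\[
\int_{\partial Q}\varphi\,d\sigma_Q<0,
\]
and $\varphi>0$ on some edge of $Q$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{polygon} to $\{|x_1|+|x_2|\le1\}$ with $z_p=p$. Take $a_p=1$ at $(\pm1,0)$ and $a_p=3$ at $(0,\pm1)$. As $n\to\infty$, the projection of $|x_1|$ tends to the constant $1/3$. The boundary integral tends to $2\cdot\frac23-6\cdot\frac13<0$. On the edge $e_{(1,0)}$, the function tends to $2/3$. Fix $n$ large and dilate the polygon so that its vertices are integral. Neither the dilation nor the passage to the lattice $\Z^2$ changes these signs.
\end{proof}

Write $Q=\{x:\nu_i\cdot x\le c_i,\ i\in\Z/M\Z\}$, with primitive normals $\nu_i$ in cyclic order. Number the edges so that $\varphi>0$ on the first one. The pyramid
\[
P_0=\{(rx,r):\ x\in Q,\ 0\le r\le1\}
\]
has lateral facets $F_i$ with normals $u_i=(\nu_i,-c_i)$, and a base with normal $e=(0,0,1)$. Each triple $u_i,u_{i+1},e$ is a basis of $\Z^3$. Any three distinct vectors $u_i$ are linearly independent, since they span extreme rays of the normal cone at the apex.

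The formula $f(rx,r)=r\varphi(x)$ defines a function which extends to a convex function on $\R^3$. It is orthogonal to the affine functions in $L^2(P_0)$, and its integral over the base is zero. On the lateral facets, $d\sigma_{P_0}=r\,dr\,d\sigma_Q$. Hence
\begin{equation}\label{pyramid}
\pi_{P_0}f=0,\qquad\int_{\partial P_0}f\,d\sigma_{P_0}=\frac13\int_{\partial Q}\varphi\,d\sigma_Q<0,\qquad f\ge0\ \text{ on }F_1 .
\end{equation}

\subsection{Nearly rigid fans}
The next construction uses the cyclic pattern of the classical nonprojective toric threefold \cite{Oda}. We perturb the pattern so that the fan remains projective.

\begin{lemma}\label{fans}
Let $o$ be an interior point of the cone spanned by the $u_i$, and let $\delta>0$. There are vectors $v_i\in\R^3$ with $|v_i-(u_i+o)|<\delta$, and a smooth projective fan which contains, for every $i$, the cone spanned by $u_i,u_{i+1},e$ and the cone spanned by $u_i,v_{i+1}$.
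\end{lemma}

\begin{proof}
The linear form $o$ is negative on $P_0\setminus\{0\}$. Choose $\tau>0$ such that $o\cdot z<-\tau$ on the base. Let $z_i$ be the point of the edge $F_i\cap F_{i+1}$ with $o\cdot z_i=-\tau$. Then
\[
(u_l+o)\cdot z_i\le-\tau,
\]
with equality exactly when $l\in\{i,i+1\}$. On the base, $(u_l+o)\cdot z<-\tau$.

Choose $v_l$ very close to $u_l+o$ in the open half-space $\{v:v\cdot z_l<v\cdot z_{l-1}\}$. We also require that a positive multiple of $v_l$ forms, with $u_{l-1}$, a part of a basis of $\Z^3$. Such vectors are dense. Indeed, in a basis whose third vector is $u_{l-1}$, they are the positive multiples of the integer vectors whose first two coordinates are coprime.

Consider the polytope
\[
P_0\cap\bigcap_l\{z:\ v_l\cdot z\le v_l\cdot z_{l-1}\}.
\]
It coincides with $P_0$ near the base. It contains each $z_i$, and the constraints active at $z_i$ are exactly those with normals $u_i,u_{i+1},v_{i+1}$. These vectors are linearly independent. Thus the normal fan of the polytope contains all the cones in the statement, and these cones are smooth.

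By \cite[Theorem~11.1.9]{CoLS}, every fan has a smooth refinement which contains all its smooth cones and induces a projective morphism. This refinement is the required fan.
\end{proof}

Apply Lemma~\ref{fans} with $o$ tending to $u_1+u_2$ and $\delta$ tending to $0$. We obtain smooth projective fans $\Sigma_j$ and vectors $v_i^j$ such that
\[
v_i^j\to u_i+u_1+u_2\qquad\text{as }j\to\infty .
\]

\begin{prop}\label{rigid}
Let $P_j$ be any polytopes with normal fans $\Sigma_j$, for $j$ in an infinite set. After translations, dilations and passage to a subsequence, the following assertions hold.
\begin{enumerate}
\item $P_j\to P_0$ in the Hausdorff distance.
\item $\sigma_{P_j}$ converges weakly to a measure $\sigma_\infty$, and $\sigma_{P_0}-\sigma_\infty$ is a nonnegative measure carried by $F_1$.
\end{enumerate}
\end{prop}

\begin{proof}
Normalize $P_j$ to contain the origin and to have diameter $1$. By the choice of $\Sigma_j$, there is a point $z_i^j\in P_j$ maximizing both $u_i$ and $v_{i+1}^j$. There is also a vertex $b_i^j$ maximizing $u_i$, $u_{i+1}$ and $e$. Along a subsequence, $P_j\to P_\infty$, $z_i^j\to z_i$ and $b_i^j\to b_i$.

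Put $o=u_1+u_2$. On $P_\infty$, the point $z_i$ maximizes $u_{i+1}+o$, and the point $z_{i+1}$ maximizes $u_{i+1}$. Hence
\[
o\cdot(z_i-z_{i+1})\ge u_{i+1}\cdot(z_{i+1}-z_i)\ge0 .
\]
The left-hand sides add up to zero around the cycle, so all these inequalities are equalities. Thus $z_i$ maximizes both $u_i$ and $u_{i+1}$, and $o\cdot z_i$ does not depend on $i$.

In particular, $z_1$ maximizes $u_1$ and $u_2$. Since $o\cdot z_i=o\cdot z_1$, so does every $z_i$. For $3\le i\le M$, the difference $z_i-z_{i-1}$ is then orthogonal to $u_1$, $u_2$ and $u_i$, so it is zero. The point
\[
z=z_2=z_3=\dots=z_M
\]
therefore maximizes all the $u_i$.

It follows that the supporting half-spaces of $P_\infty$ with normals $u_i$ and $e$ intersect in a set $z+cP_0$ with $c\ge0$. The vertices of this set are $z$ and the $b_i$, and they belong to $P_\infty$. Hence $P_\infty=z+cP_0$. We have $c>0$, since the diameter is $1$. A further translation and dilation gives (i).

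For a unit vector $\nu$, let $\omega(\nu)=1/|u|$ if $\nu=u/|u|$ with $u\in\Z^3$ primitive, and let $\omega(\nu)=0$ otherwise. This function is bounded and upper semicontinuous. The image of $\cH^2$ on the boundary of a convex body under the map (point, outer normal) depends weakly continuously on the body \cite[Section~4.2]{Sch}. Therefore, for every continuous $\chi\ge0$,
\[
\limsup_{j\to\infty}\int\chi\,d\sigma_{P_j}\le\int\chi\,d\sigma_{P_0}.
\]
Along a subsequence, $\sigma_{P_j}$ thus converges to a measure $\sigma_\infty\le\sigma_{P_0}$.

For $i\ne1$, the facet of $P_j$ with normal $u_i$ contains the triangle with vertices $z_i^j,b_{i-1}^j,b_i^j$. This triangle converges to $F_i$. Likewise, the facet with normal $e$ contains all the $b_i^j$, and their convex hull converges to the base. Hence $\sigma_\infty\ge\sigma_{P_0}$ outside $F_1$, which proves (ii).
\end{proof}

\subsection{Instability of all Kähler classes}
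\begin{theorem}\label{thm empty}
For every $d\ge3$, there is a smooth projective toric variety $Y$ of dimension $d$ with $\cS(Y)=\emptyset$. In particular, no Kähler class on $Y$ contains an extremal metric.
\end{theorem}

\begin{proof}
Suppose that, for infinitely many $j$, some polytope $P_j$ with normal fan $\Sigma_j$ is semistable. Semistability is preserved by translations and dilations, so we may assume the conclusions of Proposition~\ref{rigid}. Let $f$ be as in \eqref{pyramid}. Then $\pi_{P_j}f\to\pi_{P_0}f=0$. By \eqref{proj} and \eqref{pyramid},
\[
0\le\lim_{j\to\infty}\cL_{P_j}(f)=\int f\,d\sigma_\infty\le\int f\,d\sigma_{P_0}<0,
\]
which is a contradiction.

Thus, for $j$ large, the toric threefold $X_j$ with fan $\Sigma_j$ satisfies $\cS(X_j)=\emptyset$. Every polytope of $Y=X_j\times\mathbb P^{d-3}$ is a product, so $\cS(Y)=\emptyset$ by Remark~\ref{rem product}. The last assertion follows from Theorem~\ref{criterion}(i).
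\end{proof}

\end{document}
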